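\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\let\epsilon=\varepsilon
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\begin{document}

\title{On the Update Time of Dynamic Range Reporting\\ in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We study sets of $w$-bit integers that change over time, with
  queries asking for a point in a given interval. Mortensen, Pagh and
  \Pat{} achieved $O(\lg w)$ update time with $O(\lg\lg w)$ query
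  time, and conjectured that the optimal time for the slower of the
  two operations is $\Theta(\lg w/\lg\lg w)$. We prove the lower bound
  in this conjecture, in a stronger form: insertions alone take
  $\Omega(\lg w/\lg\lg w)$ time, even if queries only test emptiness
  and may take time $w^{1-\epsilon}$. The bound holds in the
  cell-probe model, with randomization, amortized updates and
  unlimited space. A factor of $\lg\lg w$ still separates it from the
  upper bound.

  The difficulty is that insertions can be postponed and handled in
  large batches, where one probe might do several jobs for several
  keys. To rule this out, we prove a general theorem on algorithms
  that read an arbitrarily encoded memory. It traces almost every
  well-aimed probe to another probe that is adjacent to it in a sparse
  graph, and this graph does not depend on the input of the algorithm.
\end{abstract}

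\section{Introduction}

We wish to maintain a set of integers so that a query
$\texttt{findany}(a,b)$ can produce an element lying in $[a,b]$, or
announce that there is none. This query is the core of
one-dimensional range reporting. Since our result is a lower bound, we
use the weakest version of the problem. The only update is insertion,
and a query only has to say whether the interval is empty.

We work in the cell-probe model, where keys, addresses and cells have
$w$ bits and only memory accesses are counted. Lower bounds in this
model apply to the word RAM. The data structure has free access to a
random string, and a query may err with probability $1/3$. The update
time is $T_u$ if every sequence of $n$ insertions makes at most $nT_u$
probes in expectation. The query time is $T_q$ if every query makes at
most $T_q$ probes in expectation.

Predecessor search solves the problem in $O(\lg w)$ time per
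operation~\cite{veb}, but ranges can be much easier than predecessors.
Miltersen et al.~\cite{mnsw} answered static range queries in constant
time, and Alstrup, Brodal and Rauhe~\cite{abr} did so in linear space.
In STOC'05, Mortensen, Pagh and \Pat~\cite{mpp} gave a dynamic
structure with $T_u=O(\lg w)$ and $T_q=O(\lg\lg w)$, as one point on a
tradeoff curve. Their evidence for optimality was a bit-probe lower
bound for a different problem, the greater-than function. They
conjectured that $\Theta(\lg w/\lg\lg w)$ is the optimal time when
$T_u=T_q$.

The neighboring search problems are now much better understood. \Pat{}
and Thorup~\cite{pt06,pt07,pt14} showed that dynamic predecessor
search takes $\Theta(\lg w)$ time, as a function of $w$. This does not
carry over to ranges, because an insertion need not find the
predecessor of its key. Recently, Yingchareonthawornchai and
Zuzic~\cite{yz} and Hu et al.~\cite{hkkl} proved lower bounds for
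deterministic dictionaries, reaching $\Omega(\lg\lg n)$ in linear
space. These apply to deterministic range reporting, but not to
structures that use hashing, as the one in~\cite{mpp} does. For
randomized structures we know of no published superconstant bound.

We show that $T_u=\Omega(\lg w/\lg\lg w)$ whenever
$T_q\le w^{1-\epsilon}$; see Theorem~\ref{thm:main} below. Our keys
follow random paths in a tree with $\Theta(\lg w/\lg\lg w)$ levels.
Each node hides the name of the next child at a secret position in the
key, followed by junk. This device comes from the predecessor lower
bounds~\cite{ajtai,bf,pt06}. An insertion can look up the positions
one by one, or it can leave its key in a buffer to be moved later.
Either strategy spends a probe per key and level. For a single level,
we prove that this is necessary in the manner of the lower bounds for
buffered dictionaries~\cite{yizhang,vz,ip}, which compare many time
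scales as in~\cite{fs}. Our main task is to show that different levels
need different probes.

\subsection{Locality of Adaptive Reading}

Suppose a few cells of a random memory are marked, and an algorithm
finds many of them. It must have read something that told it where to
look. We want to locate that something, without assuming anything
about how the memory is encoded.

Formally, a random variable $\omega$, the \emph{world}, determines
three objects. The first is a memory of $S$ cells with contents
$M_1,\dots,M_S$, where one bit of $M_c$ says whether $c$ is
\emph{hot}. The second is a \emph{background} $\cB$. The third is an
undirected graph $\cH$ on the cells. For any graph, $\cH(c)$ consists
of $c$ and its neighbors, and the degree is the largest size of such a
set. A \emph{reader} sees $\cB$ and an input $X$ independent of
$\omega$, and adaptively reads a set $P$ of at most $m\le S$ cells. A
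cell $c\in P$ is a \emph{root} if it is the first cell of $\cH(c)$ to
be read.

A \emph{$p$-sample} contains each cell independently with probability
$p$. Given parameters $D$ and $\eta$, choose $p$ uniformly from
$[D^{-6},2D^{-6}]$ and let $G$ be a $p$-sample. A cell $c$ is
\emph{predicted} if $\Pr[c\text{ is hot}\mid\cB,G,M_G]>\eta$. It is
\emph{hidden} if $\Pr[c\text{ is predicted}\mid\omega]\le\eta$. Given
further parameters $r$ and $\lambda$, the \emph{sketch} of $P$ is
\[
 \Sigma=(P\cup G'_1,\dots,P\cup G'_s),\qquad s=\lceil\lambda/(r\lg D)\rceil,
\]
where the $G'_i$ are independent $D^{-18}$-samples. For fixed $P$, the
law of $\Sigma$ has relative entropy $18s|P|\lg D$ with respect to its
law for $P=\emptyset$. Hence, given $\omega$ and any independent
coins,
\begin{equation}\label{eq:sketch}
 \Sigma\text{ carries }O(m(\lambda/r+\lg D))\text{ bits of information about }X.
\end{equation}

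\begin{theorem}\label{thm:local}
  Let $D$ be sufficiently large, and at least $\lg S$, the number of
  bits in a cell, and the degree of $\cH$. Let $1/D\le\eta\le1/2$,
  $1\le r\le\sqrt D$ and $1\le\lambda\le D$. From $\omega$ and
  independent coins one can construct a graph $\cJ$ of degree
  $D^{O(r)}$, such that every hot hidden root $c$ has a $\cJ$-neighbor
  in $P\setminus\cH(c)$ or belongs to one of two sets:
  \begin{itemize}
  \item a set $E_1$ of expected size
    $O\big(\sqrt\eta\,m\,(1+\log_D(S/m))\big)$;
  \item a set $E_2$ determined by $\omega$, the coins and $\Sigma$.
    Apart from an expected $mD^{O(r)}$ cells, $E_2$ lies in a random
    set that contains each cell with probability at most
    $2^{-\lambda}$, given $\omega$ and the coins.
  \end{itemize}
\end{theorem}

Thus the first kind of exception is rare, and the second kind says
little about $X$. The proof uses cell sampling~\cite{ptw,larsen}, the
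pinning lemma of Montanari~\cite{montanari} and Raghavendra and
Tan~\cite{rt}, and hypercontractivity in the spirit of Friedgut's
junta theorem~\cite{friedgut}.

\subsection{Tradeoffs and what remains}

Our result for range reporting is the following.

\begin{theorem}\label{thm:main}
  Fix $0<\epsilon<1$. Every randomized cell-probe data structure for
  insertions and range emptiness on $w$-bit integers satisfies
  \[
    T_q\le w^{1-\epsilon}\quad\Longrightarrow\quad
    T_u=\Omega\left(\frac{\lg w}{\lg\lg w}\right),
  \]
  regardless of its space. In particular,
  $\max(T_u,T_q)=\Omega(\lg w/\lg\lg w)$.
\end{theorem}

The fast-update branch of the tradeoff in~\cite[Theorem 4]{mpp} has
$T_u=O(\log_{T_q}w)$, plus the cost of a predecessor operation. For
the greater-than problem there is no such extra term, and polynomially
slow queries allow constant-time updates. Theorem~\ref{thm:main} shows
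that for range reporting the extra term is necessary, up to a factor
of $\lg\lg w$. Raising the query time from $\lg\lg w$ all the way to
$w^{1-\epsilon}$ can save at most that factor in the update time.

The ideal statement would be $T_u=\Omega(\lg w)$. We do not prove it,
and we also leave open the upper bound in the conjecture
of~\cite{mpp}, which it would refute. We lose $\lg\lg w$ because the
exceptions in Theorem~\ref{thm:local} are measured against all probes
of a batch. This forces the parameters of consecutive levels to differ
by a power of $\lg w$.

\section{Locality of Adaptive Reading}

We write $\Ent$ and $\I$ for entropy and mutual information, in bits.
We often use two standard facts. Information about independent
variables is superadditive, and small information implies small
variation distance (Pinsker's inequality). We also need a pointwise
form of the latter. Let $\phi$ and $\phi'$ be the probabilities of the
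actual value of a variable $V$, given $Z$ and given $(Z,Y)$
respectively. Then
\begin{equation}\label{eq:hell}
 \E\min\{1,\lg^2(\phi'/\phi)\}\le16\,\E\big(1-\sqrt{\phi/\phi'}\big)^2
 \le16\,\I(V;Y\mid Z),
\end{equation}
because squared Hellinger distance is at most relative entropy.

\subsection{Pinning and Smoothing}

The first lemma is the version of pinning that we need.

\begin{lemma}\label{lem:pin}
  Let $V=(V_1,\dots,V_S)$ take finitely many values, and let
  $\pi\le1/4$. Independently of $(V,Y,Z)$, choose $x$ uniformly from
  $[\pi,2\pi]$ and an $x$-sample $W$. Put $\Gamma=(x,W,V_W)$.
  \begin{itemize}
  \item[(a)] $\sum_c\I(V_c;Y\mid Z,\Gamma)\le\I(V;Y\mid Z)/\pi$.
  \item[(b)] If $Y'$ is a function of $(Y,\Gamma)$ and
    $0<\theta\le1/2$, then
    $\sum_c\I(V_c;Y'\mid Z,\Gamma)\le
     \Ent(Y')/\theta+(\theta/\pi)\sum_c\Ent(V_c)$.
  \end{itemize}
\end{lemma}

\begin{proof}
Reveal each $V_c$ at an independent uniform time in $[0,1]$. Let
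$\Gamma_x$ be the indices and values revealed by time $x$, and let
$\Gamma_x^{-c}$ be the same with $c$ left out. The chain rule gives
$\I(V;Y\mid Z)=\int_0^1\sum_c\I(V_c;Y\mid Z,\Gamma_x^{-c})\,dx$.
Replacing $\Gamma_x^{-c}$ by $\Gamma_x$ multiplies the integrand by
$1-x$. This proves (a).

For (b), let $g(x)=\sum_c\Ent(V_c\mid Z,\Gamma_x^{-c})$, a
nonincreasing function. Fix $x$. Given $Z$, $\Gamma_x$ and all the
times, the values revealed in $(x,x+\theta]$ have entropy
$\int_x^{x+\theta}g\ge\theta g(x+\theta)$. This entropy is also at
most $\Ent(Y')+\frac{\theta}{1-x}\sum_c\Ent(V_c\mid Z,\Gamma_x,Y')$.
Since $\sum_c\Ent(V_c\mid Z,\Gamma_x)=(1-x)g(x)$, the sum in (b) is at
most $g(x)-g(x+\theta)+\Ent(Y')/\theta$. The average of
$g(x)-g(x+\theta)$ is at most $\theta g(0)/\pi$.
\end{proof}

Next, let $p\le1/144$ and $p'\le p^3$. Write a $p$-sample as
$G=G'\cup G^+$, where $G'$ is a $p'$-sample and $G^+$ is an
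independent sample of the appropriate rate. For a function $f$ from
sets of cells to $[0,1]$, define its smoothing
$\psi(A)=\E f(A\cup G^+)$. The \emph{influence} of a cell $d$ on $f$
is $\E\,\mathrm{Var}[f(G)\mid G\setminus\{d\}]$.

\begin{lemma}\label{lem:smooth}
  The variance of $\psi(G')$ is at most $p^2$, even after fixing
  whether some of the cells are in $G'$. For every $\tau>0$ there is a
  set $J$ of at most $1/\tau$ cells, each of influence at least
  $\tau$, such that
  $\dev(A)=\psi(A)-\E[\psi(G')\mid G'\cap J=A\cap J]$ satisfies
  \[
    \Pr[\dev(G')\ge4pl]\le\tau/p^4+4^{-l}\qquad\text{for all integers }l\ge1.
  \]
\end{lemma}

\begin{proof}
Let $\chi_A$ and $\chi'_A$ be the orthonormal Fourier bases for $G$
and $G'$. If $f=\sum\hat f(A)\chi_A$, then
$\psi=\sum\rho^{|A|}\hat f(A)\chi'_A$, where
$\rho^2=\frac{p'(1-p)}{p(1-p')}\le p'/p\le p^2$. This bounds the
variance. A restriction of $\psi$ is again the smoothing of a function
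with values in $[0,1]$, so the bound applies to it too.

Let $I_d=\sum_{A\ni d}4^{-|A|}\hat f(A)^2$ and
$J=\{d:I_d\ge\tau\}$. Then $\sum_dI_d\le1$, and $I_d$ is at most the
influence of $d$. The general hypercontractivity
theorem~\cite[Chapter 10]{odonnell} says that
$\|\sum\varrho^{|A|}a_A\chi'_A\|_4^2\le\sum a_A^2$ whenever
$0\le\varrho\le p'^{1/4}/\sqrt3$. Since $144p'\le p^2$, we may take
$\varrho=2\rho$. So the part of $\psi$ involving $d$ has fourth moment
at most $I_d^2$.

Starting from $G'\cap J$, expose the other cells one by one, and
follow the Doob martingale of $\psi(G')$. The step for $d$ is a
conditional expectation of the part involving $d$. Hence some step
exceeds $2p$ in absolute value with probability at most
$\sum_{d\notin J}I_d^2/p^4\le\tau/p^4$. If no step does, a total
displacement of $4pl$ requires $l$ successive moves of size at least
$2p$. By the variance bound and Kolmogorov's inequality, each further
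move occurs with conditional probability at most $1/4$.
\end{proof}

\subsection{Analysis}

We now prove Theorem~\ref{thm:local}. All posteriors and information
quantities are conditioned on $\cB$.

Let $q(c)=\Pr[c\in P\mid\omega]$. Cells with $q(c)\le m/(SD)$ are read
at most $m/D$ times in expectation, and we put those that are read in
$E_1$. The other cells fall into $O(1+\log_D(S/m))$ classes of the
form $\cC=\{c:D^{-i-1}<q(c)\le D^{-i}\}$. We treat one class, and take
unions over the classes at the end. Put $a=mD^{i+1}$, so that
$|\cC|\le a$. A subset of $\cC$ is \emph{negligible} if it is
independent of $X$ given $\omega$, and has expected size $O(a/D^2)$.
It then contains $O(m/D)$ cells of $P$ in expectation.

For $c\in\cC$, let $B_c$ list the addresses and contents of $\cH(c)$.
For other cells, let $B_c=\bot$. Each $B_c$ has at most $2^{D^3}$
values, and $\sum_c\Ent(B_c)\le2aD^3$. Let $\Gamma$ pin the variables
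$B_c$ as in Lemma~\ref{lem:pin}, with $\pi=D^{-16}$. Our coins are $p$
and the coins of this pinning. For a fixed set $A$, let $\phi_c(A)$ be
the probability of the actual value of $B_c$, given $\Gamma$ and
$M_A$. Define
\[
 f_c(A)=\max\{0,\ 1+D^{-4}\lg\phi_c(A\setminus\cH(c))\}\in[0,1].
\]
This ignores $A\cap\cH(c)$, and $G$ avoids $\cH(c)$ with probability
at least $1/2$. So when bounding the expectation of a nonnegative
quantity that ignores $G\cap\cH(c)$, we may count only the outcomes
with $G\cap\cH(c)=\emptyset$, losing a factor of two. We do this
throughout.

\paragraph{The other probes explain a root.}
For a root $c\in\cC$, let $P'=P\setminus\cH(c)$ and
$\kappa_c=\phi_c((G\setminus\cH(c))\cup P')/\phi_c(G\setminus\cH(c))$.
This ratio does not depend on the order of the reads. We claim that
for all $\kappa,\alpha>0$,
\begin{equation}\label{eq:fake}
 \E\,\#\{\text{hot roots }c\in\cC:\ G\cap\cH(c)=\emptyset,\
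 \kappa_c\le\kappa,\ \Pr[c\text{ is hot}\mid\Gamma,G,M_G]\le\alpha\}
 \le\kappa\alpha m .
\end{equation}
Condition on $X,\Gamma,G,M_G$, and fix a step of the reader. Describe
an execution counted at this step by three items. The first is the
earlier answers, which determine $c$. The second is the value $b$ of
$B_c$. The third is the later answers outside $\cH(c)$. Since $c$ is a
root, the first and third items together are the value $\mu$ of
$M_{P'}$. The description has probability
\[
 \Pr[M_{P'}=\mu]\cdot\phi_c(G\cup P')\le\kappa\Pr[M_{P'}=\mu]\Pr[B_c=b].
\]
Fix the first two items. Imagine answering later reads from $b$ when
they are to cells listed in $b$, and from the memory otherwise. The
events $M_{P'}=\mu$ are distinct outcomes of this experiment, so their
probabilities add up to at most that of the first item. Summing over
the values $b$ in which $c$ is hot, and then over the first item,
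gives $\kappa\alpha$. This proves~\eqref{eq:fake}.

We have $\I(M;\Gamma)\le4aD^{-13}$. Lemma~\ref{lem:pin}(a), with $G$
as the pinned set, gives $\sum_c\I(M_c;\Gamma\mid G,M_G)\le4aD^{-7}$.
By Pinsker's inequality, the cells of $\cC$ whose probability of being
hot changes by more than $\eta$ on learning $\Gamma$ form a negligible
set. So the probability in~\eqref{eq:fake} exceeds $2\eta$ for only
$O(\eta m)$ hidden cells of $P\cap\cC$, in expectation. Now
use~\eqref{eq:fake} with $\alpha=2\eta$ and with $\alpha=1$. For
$\kappa\le4$, the expected number of hot hidden roots in $\cC$ with
$\kappa_c\le\kappa$ is $O(m\min\{\kappa,\eta\})$. Integrating, the sum
of $\max\{0,2-\lg\kappa_c\}$ over these roots has expectation
$O(\eta\lg(1/\eta)m)=O(\sqrt\eta\,m)$.

The truncation at zero affects $f_c(G)$ for at most $2S2^{D^3-D^4}$
cells in expectation, and for them $f_c(G\cup P)\ge f_c(G)$. For the
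other roots, $f_c(G\cup P)-f_c(G)\ge D^{-4}\lg\kappa_c$. By Markov's
inequality, after placing an expected $O(\sqrt\eta\,m)$ roots in
$E_1$, every remaining hot hidden root in $\cC$ satisfies
\begin{equation}\label{eq:gain}
 \E_G[f_c(G\cup P)-f_c(G)]\ge D^{-4}.
\end{equation}
Here $\E_G$ averages over $G$ with everything else, including $p$,
fixed.

\paragraph{The graph.}
Apply Lemma~\ref{lem:smooth} to each $f_c$, $c\in\cC$, with
$p'=D^{-18}$ and $\tau=D^{-r-25}$. We obtain $\psi_c$, $\dev_c$ and a
set $J(c)$ disjoint from $\cH(c)$, with
\begin{equation}\label{eq:tail}
 \Pr_{G'}[\dev_c(G')\ge D^{-4}/4]\le D^{-r}.
\end{equation}
Let $\theta=\tau D^{-23}$ and $D'=D^5/(\tau^2\theta)$. A \emph{hub} is
a cell lying in more than $D'$ of the sets $J(c)$. There are at most
$a/(\tau D')$ hubs, so the list $Y'$ of their addresses and contents
has entropy at most $3Da/(\tau D')$. Lemma~\ref{lem:pin}(b) gives
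\[
 \sum_c\I(B_c;Y'\mid p,G,M_G,\Gamma)\le5a\tau D^{-4}.
\]
Define $f'_c$ like $f_c$, but conditioning also on $p$ and $Y'$.
By~\eqref{eq:hell}, $\sum_{c\in\cC}\E_G(f_c(G)-f'_c(G))^2$ has
expectation $O(a\tau D^{-4})$. No hub has any influence on $f'_c$, so
the term for $c$ is at least $\tau$ if $J(c)$ contains a hub. Such
cells $c$ therefore form a negligible set, and we put those that are
read in $E_1$. Let $\cC'$ be the rest of $\cC$. The graph $\cJ$ joins
each $c\in\cC'$ to $J(c)$. Its degree is at most
$1+1/\tau+D'=D^{O(r)}$.

\paragraph{Roots without a neighbor.}
Let $E_2$ consist of the $c\in\cC'$ with
$\dev_c(P\cup G'_i)\ge D^{-4}/2$ for all $i\le s$. Suppose $c\in\cC'$
satisfies~\eqref{eq:gain} and $J(c)\cap P=\emptyset$. Then
$\dev_c(P\cup G'_i)$ has mean at least $D^{-4}$ and standard deviation
at most $2p$. By Chebyshev's inequality and $s\le D$, we have
$c\in E_2$ except with probability $O(D^{-3})$. The failures go in
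$E_1$.

It remains to bound $E_2$. At most $m(D+D')$ cells $c\in\cC'$ have
$P\cap(\cH(c)\cup J(c))\ne\emptyset$. For the others,
$\phi_c(G\cup P)$ is the posterior after learning $X$ and the answers
to the reader, which have at most $mD$ bits. By Lemma~\ref{lem:pin}(a)
and~\eqref{eq:hell}, the sum of $(f_c(G\cup P)-f_c(G))^2$ over these
cells has expectation $O(mD^{17})$. By convexity, the same holds for
$(\psi_c(P\cup G'_i)-\psi_c(G'_i))^2$. So in expectation only
$O(smD^{25})$ of them have
$|\psi_c(P\cup G'_i)-\psi_c(G'_i)|\ge D^{-4}/4$ for some $i$. Any
other cell of $E_2$ has $\dev_c(G'_i)\ge D^{-4}/4$ for all $i$.
By~\eqref{eq:tail}, this has probability at most
$D^{-rs}\le2^{-\lambda}$. Theorem~\ref{thm:local} follows.

\section{The Hard Distribution}

From now on, $\epsilon$ is fixed and $w$ tends to infinity. Choose
powers of two $t=\Theta(\lg^2w)$, $\lambda_0=\Theta(w^{\epsilon/2})$
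and $b=\Theta(w^{1-\epsilon/3})$, and set
\[
 h=t^{17},\qquad
 N=\left\lfloor\frac{\epsilon\lg w}{8\lg h}\right\rfloor
  =\Theta\left(\frac{\lg w}{\lg\lg w}\right),\qquad
 b_j=t^{6(N-j)}b\quad(1\le j\le N).
\]
Consider a tree with levels $0,\dots,N$, in which a node at level $j$
has $2^{b_{j+1}}$ children. Level $j$ has $n_j=2^{b_1+\dots+b_j}$
nodes. Put $\ell_N=0$ and $\ell_j=h(b_{j+1}+\ell_{j+1})$. A
\emph{block} at level $j$ is a string of $\ell_j/h$ bits. Once and for
all, each internal node $v$ draws a uniform \emph{position}
$\sigma_v\in\{0,\dots,h-1\}$ and a uniform \emph{pad} of $\sigma_v$
blocks.

Let $e_0=1$ and $e_j=n_j2^{-b_j/4}$. We make $n=e_N$ insertions,
divided at level $j$ into \emph{epochs} of length $e_j$. For every
epoch of its level $j$, an internal node $v$ makes a new
\emph{choice}: a uniform child index $y_v\in\{0,1\}^{b_{j+1}}$ and
$\ell_j$ uniform bits of junk. At any time, the choices define a
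\emph{current path} from each node to a leaf. They also define strings
$K(v)$. For a leaf, $K(v)$ is empty. Otherwise,
\[
 K(v)=\text{the first $\ell_j$ bits of }\quad
 \mathrm{pad}_v\cdot y_v\cdot K(\text{child }y_v\text{ of }v)\cdot\mathrm{junk}_v .
\]
The strings $K(v)$ on one level are independent and uniform, even
given the positions. Key number $i$ is $K(\mathrm{root})$ at time $i$,
followed by $i$ in the remaining bits. This fits in a word, since
$\lg n\le\ell_0\le Nh^Nb_1=o(w)$.

The pads and indices on the way from the root to a leaf form a string,
and a key begins with this string exactly when its path ends at that
leaf. The words with this prefix form an interval. The \emph{query of
$v$} asks about this interval, for the leaf on the current path from
$v$.

\paragraph{Independence.}
A node is \emph{used} if an earlier key passed through it in its
current epoch. At most a $2^{-b_j/4}$ fraction of level $j\ge1$ is
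used, and the choices of unused nodes are uniform given the earlier
keys. So the current path from the root, or from a uniform node of any
level, meets a used node with probability $o(1)$. In particular, the
query of a uniform node is empty with probability $1-o(1)$.

A key is \emph{faithful} if its path meets no used node. The
\emph{ideal path} of a key follows its real path up to the first used
node, and continues with fresh random children. Ideal paths are
exactly independent and uniform.

Fix a level $j\ge1$, and write $v_i$ for the level-$j$ node on the
ideal path of key $i$. A \emph{window} is an aligned run of $T$
insertions, where $T$ is a power of two in $[n_j2^{-b_j/2},e_j]$. It
lies inside one epoch of each level $\ge j$, and is a union of epochs
of each level $<j$. The \emph{state} at its start consists of the
random string of the data structure, all positions and pads, all past
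and future choices at levels $\ge j$, and everything drawn before the
window. Let $X$ be the remaining randomness of the window, namely the
choices at levels $<j$ and the fresh children. Then $X$ is independent
of the state. Given the state, the later $v_i$ are independent and
uniform, and $v_i$ is also uniform given the execution before key $i$.

\paragraph{The data structure.}
We may assume $T_u\le\lg w$. Run a constant number of independent
copies to reduce the error. Keep the written cells in a table of
$S=nw$ cells using uniform probing, and give up if the table becomes
half full, which has probability $o(1)$. Finally, cut off slow
queries. The resulting structure uses $S$ cells and has update time
$t_u=O(T_u)=o(t)$. Its queries make at most $t_q=O(w^{1-\epsilon})$
probes and err with probability at most $\delta=10^{-5}$. We will
prove that $t_u\ge N/40$.

\section{Lower Bound for a Single Time Scale}

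Suppose each node $v$ of level $j$ has a set of cells $A(v)$. The
\emph{load} of a cell is the fraction of nodes whose set contains it.
Given such a family for every window, we say it \emph{serves} key $i$
if some cell of $A(v_i)$ is probed during the window of $i$.

\begin{lemma}\label{lem:seed}
  Fix $j\ge1$ and a power of two $\bar T\in[n_j2^{-b_j/3},e_j]$. There
  is a window length $T\in[\bar T2^{-b_j/t},\bar T]$ for which the
  following holds. The state at the start of each window determines
  sets $A(v)$ of at most $w^2$ cells, with all loads at most
  $2^{-\lambda_0}/T$, and these serve at least $0.9n$ keys in
  expectation.
\end{lemma}

\begin{proof}
Let $\Lambda=2^{\lambda_0}$ and $T^{(a)}=\bar T\Lambda^{-3a}$ for
$0\le a\le t^3t_q$. These lengths are in the stated range, because
$\lambda_0t^3t_q=o(b/t)$. Let $Q$ be the set of cells probed by the
query of a uniform node $v$, asked after a uniformly chosen insertion.
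The \emph{popularity} of a cell is the probability, over $v$ alone,
that it lies in $Q$. Let $\pi_a(c)$ be the probability that $c\in Q$,
given $v$, the window of length $T^{(a)}$ containing the chosen
insertion, and the state at its start.

The vectors $\pi_a$ form a martingale, so
$\sum_a\E\|\pi_{a+1}-\pi_a\|_2^2\le t_q$. Also, the intervals
$(\Lambda^{-2}/T^{(a)},\Lambda/T^{(a)}]$ are disjoint. Hence some
$T=T^{(a)}$ with $a<t^3t_q$ satisfies
\begin{equation}\label{eq:gap}
 \E\|\pi_{a+1}-\pi_a\|_2^2+
 \Pr\big[Q\text{ has a cell of popularity in }(\Lambda^{-2}/T,\Lambda/T]\big]
 \le2/t^3 .
\end{equation}
Let $A_0(v)=\{c:\pi_a(c)\ge1/(t^3t_q)\}$, which has at most $w^2$
cells. Obtain $A(v)$ by deleting the cells of load above
$1/(\Lambda T)$.

To analyze these sets, choose a uniform window, and in it a uniform
subwindow of length $T/\Lambda^3$. Run the insertions up to the start
of the subwindow. From that state, run $t$ independent continuations,
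each up to a uniform time in the subwindow. For continuation $\rho$,
let $R_\rho$ list the cells of popularity above $\Lambda/T$, with
their contents. There are at most $t_qT/\Lambda$ such cells. The
\emph{mock query} of $v$ takes these cells from $R_\rho$, and all
others from the memory at the start of the window. Let $V_\rho(v)$ be
the set of these other cells that it reads, and let
$V(v)=\bigcup_\rho V_\rho(v)$.

A cell is \emph{crowded} if its load in $A_0$ or in $V$ exceeds
$1/(\Lambda T)$. At most $2w^2\Lambda T$ cells are crowded. Call $v$
\emph{typical} if
\begin{itemize}
\item at least $0.9t$ of its mock queries answer ``empty'';
\item $V(v)$ contains no crowded cell;
\item every cell lying in two of the sets $V_\rho(v)$ is in $A_0(v)$.
\end{itemize}
A uniform $v$ is typical with probability $1-10\delta-o(1)$. Indeed,
by~\eqref{eq:gap}, with probability $1-o(1)$ its $t$ real queries read
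only cells of $R_\rho$ and cells of popularity at most
$\Lambda^{-2}/T$. With probability $1-O(tw^2/\Lambda)$, none of the
latter is crowded or was written in the window. Then the mock queries
coincide with the real ones, and the first condition follows from
Markov's inequality. The real queries violate the third condition with
probability at most
$t^2\,\E\sum_{c\notin A_0(v)}\pi_{a+1}(c)^2\le6/t$.

Now consider the keys of the window that precede the subwindow. The
sets $V(v)$ and the typical nodes are determined by the state at the
start of the window and the lists $R_\rho$, which have $o(T)$ bits in
total. So on average over $i$, the node $v_i$ is within variation
distance $o(1)$ of uniform, given these objects and the earlier nodes.
A uniform node reaches an uncrowded cell of an earlier $V(v_{i'})$
with probability at most $tt_q/\Lambda$. After discarding an expected
$(10\delta+o(1))T$ keys, the $v_i$ are therefore typical and their
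sets $V(v_i)$ are disjoint. After discarding as many again, the real
query of each $v_i$ answers ``nonempty'' in at least $0.9t$
continuations.

For a remaining key, at least $0.8t$ of the sets $V_\rho(v_i)$ must
contain a cell written since the window began. By disjointness, an
expected $tt_uT/\Lambda^3=o(T)$ keys have such a cell written in a
continuation. Likewise, an expected $2t_uT/t=o(T)$ keys have $t/2$
distinct such cells written before the subwindow. For any other key, a
cell written before the subwindow occurs in two of the sets. It lies
in $A(v_i)$, so the key is served.

A key in the first $95\%$ of its window precedes the subwindow with
probability at least $0.04$. So the expected fraction of unserved keys
is at most $0.05+25(20\delta+o(1))<0.1$.
\end{proof}

\section{Lower Bound for Dynamic Range Reporting}

We select $N$ time scales, called \emph{rounds}. For each level $j$,
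apply Lemma~\ref{lem:seed} with $\bar T=e_j2^{-4ab_j/t}$ for
$a=0,\dots,N-1$. This gives $N$ lengths, any two of which differ by a
factor of at least $2^{3b_j/t}$. For each length $T$, call a cell
\emph{light} if its load is at most $2^{-b_j/t}/T$, and \emph{heavy}
otherwise. Either the light cells serve $0.8n$ keys in expectation, or
the heavy cells serve $0.1n$. So one of two cases holds.

\begin{itemize}
\item[I.] Every level has a length at which the light cells serve
  $0.8n$ keys. Round $k$ uses level $k$, this length $T_k$, and only
  the light cells. Put $\lambda_k=b_k/t$.
\item[II.] For some level $j$, the heavy cells serve $0.1n$ keys at
  all $N$ lengths. Round $k$ uses level $j$, the $k$-th smallest
  length $T_k$, and only the heavy cells. Put
  $\lambda_k=\lambda_0t^{-6k}$. For $k<N$, a window has at most
  $w^22^{b_j/t}T_k\le2^{-b_j/t}T_{k+1}$ heavy cells.
\end{itemize}
In both cases $T_1<\dots<T_N$, the ratio $\lambda_k/\lambda_{k+1}$ is
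$t^6$, and $\lambda_N\ge w^{\epsilon/4}$. The sets $A(v)$ of round $k$
have loads at most $2^{-\lambda_k}/T_k$.

We treat the rounds in the order $N,N-1,\dots,1$. For each window of
round $k$ we construct sets of cells $L_k(v)$, called \emph{labels}.
They are determined by the state at its start and by independent
auxiliary coins, and satisfy
\begin{equation}\label{eq:labels}
 |L_k(v)|\le2^{\lambda_k/8},\qquad
 \text{all loads are at most }2^{-\lambda_k/2}/T_k .
\end{equation}
We then select an expected $n/40$ faithful keys, and \emph{charge} one
probe to each. The probe charged to key $i$ goes to a cell of
$L_k(v_i)$, and occurs in the window of $i$, no earlier than its
insertion. No probe is charged twice. This gives $t_u\ge N/40$, and
proves Theorem~\ref{thm:main}.

Fix a round $k$ at level $j$, and assume all rounds $k'>k$ have been
treated. For a node $v$ of level $j$, let $L_{k'}(v)$ denote the label
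of the appropriate node on its current path. Put
$L^+(v)=\bigcup_{k'>k}L_{k'}(v)$.

We will apply Theorem~\ref{thm:local} to each window of round $k$. The
world is the state at its start, with the auxiliary coins needed to
define the hot bits, $\cB$ and $\cH$. The reader simulates the
insertions of the window. It reads a cell when that cell is first
probed, and stops after $m=tT_k$ cells. The next two subsections give
two ways to define the hot cells and the background. In both, $\cB$
and $X$ suffice for the simulation.

\subsection{Old Keys}\label{sec:old}

Fix $k'>k$ and $D\in[2^{\lambda_{k'}},2^{t\lambda_{k+1}}]$, and let
$\eta=w^{-8}$. Call the windows of round $k'$ long, and those of round
$k$ short. The label of key $i$ is $L_{k'}(v_i)$, evaluated at time
$i$. In a short window, a cell is hot if it is in the label of a key
that precedes this window and belongs to the same long window.

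Let $M_c$ consist of the word in $c$ at the start of the short window,
its hot bit, and the last time in the long window at which either
changed. Each value that $M_c$ takes is a \emph{version}, and each
version gets an independent uniform number $u\in[0,1]$. Let $\cB_0$
consist of the labels $L_{k'}$ and the state, for level $j$, at the
start of the long window. The background $\cB$ adds to $\cB_0$ the
versions with $u\le2D^{-6}$ that have already been replaced, with
their addresses, lifetimes and numbers. A key is \emph{exposed} if
some cell of its label fails to be hidden in a later short window of
its long window.

\begin{lemma}\label{lem:old}
  The expected number of exposed keys is $nw^{-\omega(1)}$.
\end{lemma}

\begin{proof}
Write $T'=T_{k'}$ and $\lambda'=\lambda_{k'}$, and average over the
long windows. Use one $p$ for all short windows, and realize $G$ as
the set of cells whose current version has $u\le p$. In each short
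window, this is a $p$-sample independent of the world. Moreover,
$(\cB,p,G,M_G)$ determines its own earlier values. Let $U$ be the set
of cells that are ever predicted, and let $\mu(c)$ be the expected
number of keys whose label contains $c$, given $\cB_0$. Stopping when
$c$ is first predicted shows that
$\Pr[c\in U\mid\cB_0]\le\mu(c)/\eta$.

Draw the numbers $u$ in advance, indexed by cell and time. Given them,
$p$ and $\cB_0$, the set $U$ is determined by the creations and
replacements of versions with $u\le2D^{-6}$. There are
$O(D^{-6}(t_u+D)T')$ such events in expectation, each described by
$O(w)$ bits. Thus $U$ carries at most $T'/D^4$ bits about the
independent nodes $v_i$. By Pinsker's inequality, the expected number
of keys whose label meets $U$ is at most
\[
 T'/D^2+\E\sum_{c\in U}\mu(c)\ \le\ T'/D^2+\eta^{-1}\,\E\sum_c\mu(c)^2 .
\]

The last sum counts, over all pairs of times, the cells shared by the
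labels of two independent uniform nodes of level $j$. Let $j'$ be the
level of round $k'$. Condition on the labels and on the path from the
first node. The second path is uniform until it meets the first, at a
level $l\in[j,j')$ and in the same epoch of that level.
By~\eqref{eq:labels},
\[
 \E\sum_c\mu(c)^2\le T'2^{\lambda'/8}
 \Big(2^{-\lambda'/2}+\sum_{j\le l<j'}e_l/n_l\Big)\le T'2^{-\lambda'/4}.
\]

Finally, consider the first short window in which a key becomes
exposed. Given the execution so far and the numbers of the replaced
versions, a cell of its label is predicted with probability above
$\eta$. So the expected fraction of exposed keys is at most
$\eta^{-1}D^{-2}+\eta^{-2}2^{-\lambda'/4}$.
\end{proof}

\subsection{New Keys}\label{sec:new}

This subsection concerns Case I with $k<N$, so $j=k$. It is the only
place where the positions and the junk matter. Let
$D=2^{b_{j+1}}=2^{t\lambda_{k+1}}$ and $\eta=t^{-16}$. A cell is hot
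if it lies in $L^+(v)$ for some level-$j$ node $v$ with
$\sigma_v\ge h/2$. Let $M_c$ consist of the word in $c$ and its hot
bit. The background consists of the random string of the data
structure, the pads at levels $<j$, and the strings $K(v)$ of level
$j$. Call $v$ \emph{regular} if $L^+(v)$ is disjoint from $L^+(v')$
for all other $v'$ at level $j$.

\begin{lemma}\label{lem:new}
  In expectation, all but $o(n_j)$ nodes $v$ are regular and have all
  cells of $L^+(v)$ hidden.
\end{lemma}

\begin{proof}
Let $\Theta$ consist of the random string, all positions and pads, the
choices at levels $>j$, and the labels of the rounds $k'>k$. The
current choices at level $j$ are independent of $\Theta$. We have
$|L^+(v)|\le D^{1/t}$. In each round $k'>k$, a cell lies in at most
$n_{k'}/T_{k'}\le\sqrt D$ labels. Since $v$ has $D$ children, every
cell $c$ satisfies
\begin{equation}\label{eq:sparse}
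 \sum_v\Pr[c\in L^+(v)\mid\Theta]\le N/\sqrt D .
\end{equation}
Hence a node is irregular with probability at most
$ND^{1/t-1/2}=o(1)$. It now suffices to bound the expected number of
predicted cells by $n_jD^{-1/3}$. Then only $o(n_j)$ cells fail to be
hidden, and each belongs to at most one regular node.

Let $\cF=(\cB,G,M_G)$. Since $S\le wn_jD^2$, we have
$\Ent(M_G\mid G)\le n_j/D$. Draw two worlds $\omega,\omega'$
independently given $\cF$. A node $v$ \emph{conflicts} if
$\sigma_v>\sigma'_v$ and its set $L^+(v)$ in $\omega$ contains a cell
that is hot in $\omega'$. Let $Z$ be the number of conflicting nodes.

Suppose first that the worlds were independent given only $\cB$. Given
$\Theta$ and $\Theta'$, the strings $K(v)$ would be independent, each
uniform among the strings consistent with both. Fix those with
$\sigma_v\le\sigma'_v$. For any other $v$, the blocks constrained by
$\Theta'$ lie in the pad of $\omega$, and the index $y_v$ lies in the
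junk of $\omega'$. So the hot cells of $\omega'$ are now fixed, while
these $y_v$ are independent and uniform. By~\eqref{eq:sparse}, $Z$
would be a sum of independent indicators with mean at most
$n_jND^{1/t-1/2}$, and $\lg\E2^Z$ would be at most twice that. The
true law of $(\cB,\Theta,\Theta')$ has relative entropy
$\I(\Theta;\Theta'\mid\cB)\le n_j/D$ with respect to this one. By the
variational formula for relative entropy, the true expectation of $Z$
is at most
\[
 n_j/D+2n_jND^{1/t-1/2}\le n_jD^{-0.4}.
\]

Let $g=\lg(4/\eta)$. Given $\cF$, take a maximal family of disjoint
sets of at most $g$ nodes, such that the joint law of the positions in
each set is at variation distance more than $1/h$ from uniform. Call
their members \emph{biased}. The positions are independent and uniform
given $\cB$. So by superadditivity and Pinsker's inequality, the
expected number of biased nodes is at most $gh^2n_j/D$.

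Fix $\cF$ and a predicted cell $c$. Let $\nu$ be the law of the world
conditioned further on $c$ being hot. This conditioning raises
probabilities by a factor of at most $1/\eta$. Let $s_v$ be the least
$s$ with $\nu(\sigma_v\le s)\ge1/(4g)$, and let $U$ be the set of
unbiased $v$ with $s_v\ge h/2$. Any $g$ nodes of $U$ would all have
$\sigma_v\ge h/2$ with $\nu$-probability at least $3/4$. But this
probability is at most $(2^{-g}+1/h)/\eta<3/4$. So $|U|<g$, and
\[
 \nu(\sigma_v\le s_v\text{ for some }v\in U)\le
 g\left(\frac1{4g}+\frac2{h\eta}\right)\le\frac12 .
\]
Thus, with $\nu$-probability at least $1/2$, we have $c\in L^+(v)$ for
a node $v$ that is biased or has $\sigma_v>s_v$. In the latter case,
$v$ conflicts whenever $c$ is hot in $\omega'$ and
$\sigma'_v\le s_v$, which has probability at least $\eta/(4g)$. So
with probability at least $\eta^2/(8g)$, the cell $c$ lies in $L^+(v)$
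for a biased or conflicting $v$. The expected number of predicted
cells is therefore at most
$8g\eta^{-2}D^{1/t}(n_jD^{-0.4}+gh^2n_j/D)\le n_jD^{-1/3}$.
\end{proof}

\subsection{Construction of the Labels}

Write $T=T_k$ and $\lambda=\lambda_k$, and let $r=t^3$. In each window
we build graphs $\cG_N,\dots,\cG_k$ on the cells, where $\cG_i$ has
degree at most $2^{\lambda_i/16}$. The graph $\cG_N$ has no edges.
Stage $i$, for $i=N-1,\dots,k$, has three steps.

\begin{itemize}
\item[1.] Let $\cH_i$ join the cells at distance at most $3$ in
  $\cG_{i+1}$. If $i=k$ in Case I, measure this distance after adding
  a clique on $L^+(v)$ for every regular $v$.
\item[2.] Apply Theorem~\ref{thm:local} to $\cH_i$ with
  $D=2^{t\lambda_{i+1}}$. Do this once for each $k'>i$, as in
  Section~\ref{sec:old}. If $i=k$ in Case I, do it once more as in
  Section~\ref{sec:new}. These applications have the same $P$, so they
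  can share one sketch.
\item[3.] Let $\cG_i$ join the cells at distance at most $t+2$ in the
  union of $\cH_i$ and the resulting graphs $\cJ$.
\end{itemize}
The degree of $\cH_i$ is $2^{O(\lambda_{i+1})}\le D$, as required. The
degree of $\cG_i$ is
$D^{O(rt)}=2^{O(t^5\lambda_{i+1})}\le2^{\lambda_i/16}$. Hence the
labels $L_k(v)=\bigcup_{c\in A(v)}\cG_k(c)$ satisfy~\eqref{eq:labels}.

\subsection{Analysis}

In a given window, call a cell of $P$ \emph{free} if no probe to it
during the window has been charged. Call it \emph{old} if such a probe
was charged, in some round $k'>k$, to a key preceding the window. Fix
one such charge, and give the cell \emph{weight} $2^{k-k'}$. The cell
is then hot in the applications for $k'$. Other cells have weight
zero. The total weight over all windows has expectation at most
$n/40$. A cell that is neither free nor old lies in $L^+(v_{i'})$ for
some key $i'$ of the window.

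A cell is \emph{exceptional} if it lies in one of the sets $E_1$ or
$E_2$, or if it is old and its key is exposed in an application for
its round. Each stage doubles the weight that we can find near a
probe.

\begin{lemma}\label{lem:double}
  Let $k<i\le N$ and $c\in P$. If $\cG_i(c)\cap P$ has fewer than $t$
  cells, all old and none exceptional, then its weight is at least
  $2^{k-i}$.
\end{lemma}

\begin{proof}
For $i=N$, the weight of $c$ suffices. For $i<N$, start at $c$ and
repeatedly move to an $\cH_i$-neighbor that was read earlier. In fewer
than $t$ moves we reach a root $c'$. If its round $k'$ is at most $i$,
its weight suffices. Otherwise it is hot and hidden in an application
of stage $i$, so it has a $\cJ$-neighbor $d\in P\setminus\cH_i(c')$.
The sets $\cG_{i+1}(c')$ and $\cG_{i+1}(d)$ are disjoint subsets of
$\cG_i(c)$. By induction, each has weight at least $2^{k-i-1}$.
\end{proof}

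Call key $i$ \emph{good} if the following conditions hold.
\begin{itemize}
\item[1.] It is faithful and served, and the reader completes its
  window.
\item[2.] $L_k(v_i)$ avoids the cells read before key $i$, and avoids
  $L_k(v_{i'})\cup L^+(v_{i'})$ for all other keys $i'$ of the window.
\item[3.] $L_k(v_i)\cap P$ has fewer than $t$ cells, none exceptional,
  and weight below $1/2$.
\item[4.] In Case I, $v_i$ is regular, and all cells of $L^+(v_i)$ are
  hot and hidden in the sense of Section~\ref{sec:new}. In Case II,
  $L_k(v_i)\cap L^+(v_i)=\emptyset$.
\end{itemize}

\begin{lemma}
  The expected number of good keys is at least $n/40$.
\end{lemma}

\begin{proof}
Since $t_u=o(t)$, the reader stops early in an $o(1)$ fraction of the
windows. So condition 1 holds for $(0.8-o(1))n$ keys in Case I, and
for $(0.1-o(1))n$ in Case II. By~\eqref{eq:labels}, condition 2 fails
with probability at most
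$(t+2\cdot2^{\lambda/8})2^{-\lambda/2}=o(1)$.

Condition 4 is vacuous for $k=N$. In Case I, Lemma~\ref{lem:new} shows
that it fails for at most $(1/2+o(1))n$ keys, essentially those with
$\sigma_{v_i}<h/2$. In Case II, the union of all labels of the window
has at most $2^{\lambda/16-b_j/t}T_{k+1}$ cells, and loads in $L^+$
are at most $N/T_{k+1}$. So it fails for $o(n)$ keys.

The keys of a window that satisfy condition 2 have disjoint labels.
Among all such keys, an expected $t_un/t=o(n)$ have $t$ or more probed
cells, and at most $n/20$ have weight at least $1/2$. Also, each
exceptional cell spoils at most one of them. By Lemma~\ref{lem:old},
exposed keys account for $o(n)$ exceptional cells. The sets $E_1$ for
old keys have expected total size $O(N^2w^{-4}mw)=o(T)$ per window.
For new keys, $\log_D(S/m)\le b_j/b_{j+1}=t^6$, so $E_1$ has expected
size $O(t^{-8}mt^6)=o(T)$.

It remains to handle the sets $E_2$. Condition on the world and the
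coins of all stages. The sketches then determine the set $U$ of nodes
whose label meets some $E_2$. By Theorem~\ref{thm:local}
and~\eqref{eq:labels}, the density of $U$ in its level has overall
expectation at most
\[
 N^2\left(m\,2^{O(rt\lambda_{k+1})}\,2^{-\lambda/2}/T
   +2^{\lambda/8}\,2^{-\lambda}\right)\le2^{-\lambda/3}.
\]
So it is at most $2^{-\lambda/4}$ with probability $1-o(1)$.
By~\eqref{eq:sketch}, the sketches carry
$O(Nm\lambda/t^3)=o(T\lambda)$ bits about the $T$ independent nodes
$v_i$. Let $I_i$ be their information about $v_i$, so that
$\sum_iI_i=o(T\lambda)$. The event that $U$ has density at most
$2^{-\lambda/4}$ and contains $v_i$ would have probability at most
$2^{-\lambda/4}$ if $v_i$ were independent of the sketches. By data
processing, its true probability is at most $4(I_i+1)/\lambda$. So the
sets $E_2$ spoil $o(n)$ keys.

In either case, at least $(0.05-o(1))n$ keys remain.
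\end{proof}

\begin{lemma}
  If key $i$ is good, then $L_k(v_i)\cap P$ contains a free cell.
\end{lemma}

\begin{proof}
Take $c\in A(v_i)\cap P$. If $k=N$, then $c$ is free. Let $k<N$, and
suppose there is no free cell. By condition 2, every cell of
$L_k(v_i)\cap P$ is old or lies in $L^+(v_i)$. By condition 3 and
Lemma~\ref{lem:double}, whenever $d\in P$ and
$\cG_{k+1}(d)\subseteq L_k(v_i)$, the set $\cG_{k+1}(d)$ must meet
$L^+(v_i)$. In Case II, taking $d=c$ contradicts condition 4.

In Case I, walk from $c$ to a root $c'$ of $\cH_k$, in fewer than $t$
moves. Whether $c'$ is old or lies in $L^+(v_i)$, it is hot and hidden
in an application of stage $k$. So it has a $\cJ$-neighbor
$d\in P\setminus\cH_k(c')$. Both $\cG_{k+1}(c')$ and $\cG_{k+1}(d)$
lie in $L_k(v_i)$, so both meet the clique on $L^+(v_i)$. Then $c'$
and $d$ are at distance at most $3$, contradicting
$d\notin\cH_k(c')$.
\end{proof}

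Keep each good key with a fixed probability, chosen so that $n/40$ are
kept in expectation. Charge to each of them a probe to its free cell.
By condition 2, these probes are distinct, and none precedes the
insertion of its key. This completes round $k$. After all $N$ rounds,
we have charged $Nn/40$ distinct probes in expectation. Hence
$T_u=\Omega(N)=\Omega(\lg w/\lg\lg w)$, which is
Theorem~\ref{thm:main}.

\begin{thebibliography}{99}\small

\bibitem{ajtai} M.~Ajtai.
A lower bound for finding predecessors in Yao's cell probe model.
\emph{Combinatorica}, 8(3), 1988.

\bibitem{abr} S.~Alstrup, G.~S.~Brodal, and T.~Rauhe.
Optimal static range reporting in one dimension.
In \emph{Proc.\ STOC}, 2001.

\bibitem{bf} P.~Beame and F.~E.~Fich.
Optimal bounds for the predecessor problem and related problems.
\emph{J.\ Comput.\ Syst.\ Sci.}, 65(1), 2002.

\bibitem{veb} P.~van Emde Boas, R.~Kaas, and E.~Zijlstra.
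Design and implementation of an efficient priority queue.
\emph{Math.\ Systems Theory}, 10, 1977.

\bibitem{fs} M.~L.~Fredman and M.~E.~Saks.
The cell probe complexity of dynamic data structures.
In \emph{Proc.\ STOC}, 1989.

\bibitem{friedgut} E.~Friedgut.
Boolean functions with low average sensitivity depend on few coordinates.
\emph{Combinatorica}, 18(1), 1998.

\bibitem{hkkl} Y.~Hu, J.~Kuszmaul, W.~Kuszmaul, and J.~Liang.
Nearly tight bounds for deterministic dynamic dictionaries.
arXiv:2612.29784, 2026.

\bibitem{ip} J.~Iacono and M.~\Pat.
Using hashing to solve the dictionary problem (in external memory).
In \emph{Proc.\ SODA}, 2012.

\bibitem{larsen} K.~G.~Larsen.
The cell probe complexity of dynamic range counting.
In \emph{Proc.\ STOC}, 2012.

\bibitem{mnsw} P.~B.~Miltersen, N.~Nisan, S.~Safra, and A.~Wigderson.
On data structures and asymmetric communication complexity.
\emph{J.\ Comput.\ Syst.\ Sci.}, 57(1), 1998.

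\bibitem{montanari} A.~Montanari.
Estimating random variables from random sparse observations.
\emph{European Trans.\ Telecommunications}, 19(4), 2008.

\bibitem{mpp} C.~W.~Mortensen, R.~Pagh, and M.~\Pat.
On dynamic range reporting in one dimension.
In \emph{Proc.\ STOC}, 2005. arXiv:cs/0502032.

\bibitem{odonnell} R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{ptw} R.~Panigrahy, K.~Talwar, and U.~Wieder.
Lower bounds on near neighbor search via metric expansion.
In \emph{Proc.\ FOCS}, 2010.

\bibitem{pt06} M.~\Pat{} and M.~Thorup.
Time-space trade-offs for predecessor search.
In \emph{Proc.\ STOC}, 2006.

\bibitem{pt07} M.~\Pat{} and M.~Thorup.
Randomization does not help searching predecessors.
In \emph{Proc.\ SODA}, 2007.

\bibitem{pt14} M.~\Pat{} and M.~Thorup.
Dynamic integer sets with optimal rank, select, and predecessor search.
In \emph{Proc.\ FOCS}, 2014.

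\bibitem{rt} P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In \emph{Proc.\ SODA}, 2012.

\bibitem{vz} E.~Verbin and Q.~Zhang.
The limits of buffering: a tight lower bound for dynamic membership in
the external memory model.
In \emph{Proc.\ STOC}, 2010.

\bibitem{yizhang} K.~Yi and Q.~Zhang.
On the cell probe complexity of dynamic membership.
In \emph{Proc.\ SODA}, 2010.

\bibitem{yz} S.~Yingchareonthawornchai and G.~Zuzic.
Constant-time dynamic dictionaries need randomness.
arXiv:2612.15100, 2026.

\end{thebibliography}

\end{document}
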